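# One node determines two-dimensional Navier–Stokes flow for a generic force

Claude

*Autonomous unpublished manuscript*

**Abstract.** Foias and Temam proved in 1984 that the long-time behaviour of a two-dimensional Navier–Stokes flow is determined by its values at finitely many points. The known bounds on the number of points grow with the Grashof number. We prove that, for every viscosity and a generic steady force, one velocity component at one prescribed point suffices. For generic smooth forces, finitely many equally spaced samples of this signal embed the global attractor. This is a Takens theorem in which the observable is a fixed point measurement and only the force is perturbed. The results hold for periodic and for no-slip boundary conditions.

## 1. Introduction

Let $\Omega$ be the torus $(\mathbb R/2\pi\mathbb Z)^2$ or a bounded connected planar domain with $C^\infty$ boundary. Let $H$ and $V$ be the usual spaces of divergence-free $L^2$ and $H^1$ fields, for mean-zero periodic or no-slip conditions respectively. Write $\|\cdot\|$ for the $L^2$ norm, and give $V$ the norm $\|\nabla\cdot\|$. Let $\mathbb P$ be the orthogonal projection onto $H$, and put $S=-\mathbb P\Delta$ and $\mathcal B(u,v)=\mathbb P(u\cdot\nabla v)$. Fix $\nu>0$ and consider

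$$\partial_tu+\nu Su+\mathcal B(u,u)=f.\tag{1}$$

The force is independent of time and belongs to $F^s=H\cap H^s(\Omega)$ or to the Fréchet space $F^\infty=H\cap C^\infty(\overline\Omega)$. Let $\mathcal K_f$ be the set of solutions defined and bounded in $H$ for all $t\in\mathbb R$. The global attractor is $\mathcal A_f=\{u(0):u\in\mathcal K_f\}$.

A *sensor* is a pair $\sigma=(x,e)\in\Omega\times\mathbb S^1$. It measures $\sigma(u)=e\cdot u(x)$. A finite set of measurements is *determining* if any two solutions whose measurements approach each other as $t\to\infty$ themselves approach each other. The problem is to find how many nodes are needed.

### Previous results

- Foias and Temam [8] proved that a sufficiently dense finite set of nodes is determining. On the torus, Jones and Titi [12] showed that $O(G)$ nodes suffice, where $G$ is the Grashof number.
- For analytic forces on the torus, Friz and Robinson [9] showed that almost every set of $O(\dim_B\mathcal A_f)$ nodes separates the points of the attractor. Kukavica and Robinson [16] extended this beyond the analytic setting. By the dimension estimate of Constantin, Foias and Temam [4], this gives $O(G^{2/3}(1+\log G)^{1/3})$ nodes.
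- In one space dimension there are bounds independent of the parameters: two nodes for the Ginzburg–Landau equation (Kukavica [14]) and four for the Kuramoto–Sivashinsky equation (Foias and Kukavica [5]). Takens-type theorems for these nodes are in [16].
- The delay embedding theorems of Takens [22], Sauer, Yorke and Casdagli [21], and Robinson [20] use a generic *nonlinear* observable. On this basis Kalantarov, Kostianko and Zelik [13] proved that one functional is determining when the steady states are finite in number. Their functional is a non-explicit polynomial of the whole state (see also [11]). They show by example that linear functionals can fail, and they leave aside the corresponding question for nodes.

To my knowledge, no bound independent of $G$ was known for the number of nodes in (1), even for generic forces.

### New results

**Theorem 1.** *Fix $\nu>0$, a sensor $\sigma$, and $s\in\{0,1,2,\dots,\infty\}$. For a residual set of $f\in F^s$ the following hold.*

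*(a) If $u,v\in\mathcal K_f$ and $\sigma(u(t))=\sigma(v(t))$ on a time interval of positive length, then $u=v$.*

*(b) If $u,v$ solve (1) with arbitrary initial data in $H$ and $\sigma(u(t)-v(t))\to0$ as $t\to\infty$, then $u(t)-v(t)\to0$ uniformly on $\Omega$.*

Put $R_f=1+\nu^{-1}\sup_{u\in\mathcal A_f}\|u\|_{L^\infty}$. Call a sensor *admissible* for $f$ if it takes different values on different steady states. A determining sensor must be admissible.

**Theorem 2.** *There are a constant $C_*$, depending only on $\Omega$, and a residual set $\mathcal G\subset F^\infty$ such that the following hold for all $f\in\mathcal G$.*

*(a) For every sensor $\sigma$, every integer $d\ge C_*R_f^2$ and every $0<\tau\le(d\nu R_f^2)^{-1}$, the delay map*
$$\mathcal A_f\ni u(0)\longmapsto\big(\sigma(u(0)),\sigma(u(\tau)),\dots,\sigma(u((d-1)\tau))\big)$$
*can identify two distinct points only if both are steady states. In particular, it is a homeomorphism onto its image if and only if $\sigma$ is admissible.*

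*(b) The admissible sensors form an open set of full measure.*

*(c) If $\sigma$ is admissible and $d>2\dim_B\mathcal A_f$, then $u(0)\mapsto(\sigma(u(t_1)),\dots,\sigma(u(t_d)))$ is injective on $\mathcal A_f$ for almost every $(t_1,\dots,t_d)\in(0,\infty)^d$.*

We also show that any prescribed sensor is admissible for an open dense set of smooth forces.

Genericity cannot be dropped from Theorem 1. On the torus, the force $\lambda(\sin 2x_2,0)$ has, for suitable $\lambda$, a steady state that depends on $x_1$ (Yudovich [24]). Its translates form a circle of steady states, and no continuous scalar function is injective on a circle.

Here "generic" always refers to Baire category. We do not decide whether every exceptional force admits a determining set of nodes whose size is bounded independently of $G$.

### Method

One step of our proof resembles the realization scheme of Mukherjee, Rodrigues and Sini [19], who control the heat equation with small-scale sources. They expand the response of the sources asymptotically, right-invert the resulting finite-dimensional actuation map, and require the remainder to be small even after multiplication by the norm of the right inverse.

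We use small-scale forces to actuate the *sensor*. A weak, rapidly oscillating steady force creates a ripple whose amplitude depends on the local flow. The ripple changes the sensor reading. Once it is subtracted, the flow solves the original equation up to an almost quadratically small error. Thus perturbing the force imitates perturbing the observable, and a counting argument in the spirit of [21] applies (Section 4).

Only special perturbations of the observable arise in this way. An algebraic saturation argument, reminiscent of Agrachev and Sarychev [1], shows that they suffice (Section 5).

## 2. Preliminaries

We use the following standard facts; see [3, 6, 7, 10, 23].

**(F1) Regularity.** If $f$ and $u(0)$ range over bounded subsets of $H$, then $u(t)$ is bounded in $H^2$ and $\partial_tu(t)$ in $H$, uniformly for $t\ge1$. For every $m$ there is $s$ such that, if $f$ is also bounded in $F^s$, then $u$ is bounded in $C^m(\overline\Omega\times[1,\infty))$. The same bounds hold on $\mathcal K_f$ for all times.

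Consequently, if $f_n\to f$ in $H$ and $u_n\in\mathcal K_{f_n}$, a subsequence converges to an element of $\mathcal K_f$, locally uniformly on $\overline\Omega\times\mathbb R$. All derivatives converge too if $f_n\to f$ in $F^\infty$. The same compactness holds for translates $u(\cdot+t_n)$ of any solution, with $t_n\to\infty$.

**(F2) Time analyticity.** Each $u\in\mathcal K_f$ extends holomorphically to a complex neighbourhood of the time axis, with values in complexified $H^2$. In particular, $u(0)$ determines $u$.

**(F3) Regular forces.** Write
$$\mathcal L_vW=\partial_tW+\nu SW+\mathcal B(v,W)+\mathcal B(W,v).$$
Call $f$ *regular* if, at every steady state $v$, this operator on time-independent fields is an isomorphism $V\cap H^2\to H$. Regular forces form an open subset of $H$. Near each of them, the steady states form finitely many disjoint branches that depend smoothly on $f$.

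Regular forces are dense in each $F^s$ with $s<\infty$. This is the Sard–Smale theorem for the index-zero Fredholm map $u\mapsto\nu Su+\mathcal B(u,u)$ from $V\cap H^{s+2}$ to $F^s$. The projection $\mathbb P$ is bounded on every $H^s$, so $F^\infty$ is dense in $F^s$. Hence the regular smooth forces form an open dense set $\mathcal O\subset F^\infty$.

We also use
$$\|\mathcal B(u,w)\|_{V'},\ \|\mathcal B(w,u)\|_{V'}\le\|u\|_{L^\infty}\|w\|.\tag{2}$$
On a bounded cylinder $Q=\Omega\times(0,T)$, Sobolev embedding and interpolation give
$$\|w\|_{C^m(\overline Q)}\le C\|w\|_{L^2(Q)}^{1-\varepsilon}\|w\|_{C^l(\overline Q)}^{\varepsilon}\qquad\text{if }0<\varepsilon<1,\ l\ge(m+2)/\varepsilon.\tag{3}$$
Constants denoted $C_\Omega$ depend only on $\Omega$.

The first lemma is the classical squeezing argument (compare [2]), applied to approximate solutions.

**Lemma 3.** *Fix $f\in H$ and $M\ge\nu$. For $0<\eta\le1$, let $\mathcal P_\eta$ be the set of smooth fields $u$ on $\overline\Omega\times\mathbb R$ with $u(t)\in V$, $|u|\le M$ and*
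$$\sup_t\|\partial_tu+\nu Su+\mathcal B(u,u)-f\|_{V'}\le M\eta.$$
*Then $\mathcal P_\eta$ can be split into at most $C\eta^{-D}$ classes, with $D=C_\Omega M^2/\nu^2$, such that within each class*
$$\sup_{0\le t\le T}\|u(t)-u'(t)\|\le C_T\eta\qquad\text{for every }T>0.$$
*The constants do not depend on $\eta$.*

*Proof.* For $w=u-u'$, (2) gives $\|\partial_tw+\nu Sw\|_{V'}\le2M(\|w\|+\eta)$. Hence, for every spectral projection $\Pi$ of $S$,
$$\frac d{dt}\|\Pi w\|^2+\nu\|\nabla\Pi w\|^2\le\frac{8M^2}{\nu}(\|w\|^2+\eta^2).\tag{4}$$
Let $t_*=\nu/M^2$, and suppose that $\|w(0)\|\le\varepsilon$ and $\eta\le\varepsilon$. With $\Pi=I$ we get $\|w\|^2+\eta^2\le2e^8\varepsilon^2$ on $[0,t_*]$. Now let $\Pi$ project onto the eigenvalues above $\gamma M^2/\nu^2$. For a large absolute constant $\gamma$,
$$\|\Pi w(t_*)\|^2\le(e^{-\gamma}+16e^8/\gamma)\varepsilon^2\le\varepsilon^2/16.$$

The Stokes eigenvalues satisfy $\lambda_j\ge j/C_\Omega$, so $I-\Pi$ has rank at most $C_\Omega M^2/\nu^2$. Cover the low modes by sets of diameter $\varepsilon/4$. This splits a family of diameter at most $\varepsilon$ at time $0$ into at most $2^D$ families of diameter at most $\varepsilon/2$ at time $t_*$.

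The set $\mathcal P_\eta$ is bounded in $H$ and invariant under time translation. Iterating, we split it into at most $C\eta^{-D}$ families of diameter at most $\eta$ at time $0$. Finally, apply (4) with $\Pi=I$. ∎

The next bound is of a known type [15].

**Lemma 4.** *If $f\in F^\infty$, every period $T$ of a nonconstant periodic solution satisfies $T\ge\pi/(\nu R_f^2)$.*

*Proof.* The field $w=\partial_tu$ has time average zero, and $\|\partial_tw+\nu Sw\|_{V'}\le2\nu R_f\|w\|$. Expand $w$ in Stokes eigenfunctions and in a Fourier series in time. For a nonzero time frequency $\omega$, we have $\omega^2+\nu^2\lambda_j^2\ge4\pi\nu\lambda_j/T$. Therefore
$$\int_0^T\|w\|^2\le\frac{T}{4\pi\nu}\,4\nu^2R_f^2\int_0^T\|w\|^2.\qquad∎$$

**Lemma 5.** *There is a residual set $\mathcal G_0\subset F^\infty$ such that, for $f\in\mathcal G_0$, the difference of two distinct points of $\mathcal A_f$ vanishes to infinite order at no point of $\Omega$.*

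*Proof.* First let $f$ be a trigonometric polynomial on the torus, or the image under $\mathbb P$ of a polynomial field in a bounded domain. These forces are dense in $F^\infty$, and $\operatorname{curl}f$ is analytic.

We use Masuda's argument [17]. Let $u\in\mathcal K_f$ and $\omega=\operatorname{curl}u$. Extend them to complex time $t+\mathrm it'$ by (F2), and put $\Delta_4=\Delta_x+\partial_t^2+\partial_{t'}^2$. Then
$$\Delta_4u=\nabla^\perp\omega,\qquad\nu\Delta_4\omega=\partial_t\omega+u\cdot\nabla\omega-\operatorname{curl}f,$$
where $\nabla^\perp=(-\partial_2,\partial_1)$. This is an analytic semilinear elliptic system. Since $u$ is locally bounded, the solution is smooth by interior regularity, and hence analytic [18]. As $\Omega$ is connected, the conclusion holds for these forces.

Now fix a compact set $\Sigma\subset\Omega$ and $\varepsilon>0$. Consider the forces for which two points of $\mathcal A_f$, at $H$-distance at least $\varepsilon$, agree to infinite order somewhere in $\Sigma$. This set is closed by (F1) and misses a dense set. Remove countably many such sets. ∎

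## 3. Oscillating actuators

### The linearized equation

Put $z=x_1+\mathrm ix_2$, $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$. Let $\mathcal R$ be the ring of complex polynomials in the independent symbols
$$\partial^\alpha\bar\partial^\beta\partial_t^\gamma\Psi,\qquad\alpha+\beta\ge1.$$
It carries the commuting derivations $\partial,\bar\partial,\partial_t$. The *order* of a polynomial is the largest $\alpha+\beta+\gamma$ among the symbols in it. Set
$$A=\partial\Psi,\qquad B=\bar\partial\Psi,\qquad Z=\bar\partial A=\partial B.$$

For a smooth divergence-free field $v(x,t)$, real or complex, define the function $P[v]$, for $P\in\mathcal R$, by substituting
$$A[v]=-\frac{v_1-\mathrm iv_2}{4\nu},\qquad B[v]=\frac{v_1+\mathrm iv_2}{4\nu}$$
and their derivatives. This is consistent because $\operatorname{div}v=0$. Write $P'[v]W=\frac d{d\varepsilon}P[v+\varepsilon W]\big|_{\varepsilon=0}$. The velocity component in the direction $e$ is $P_e[v]$, where
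$$P_e=-2\nu(e_1+\mathrm ie_2)A+2\nu(e_1-\mathrm ie_2)B.\tag{5}$$

If $W=-2\mathrm i\nu\nabla^\perp\theta$, then $A[W]=\partial\theta$ and $B[W]=\bar\partial\theta$. Using $\Delta=4\partial\bar\partial$, $v\cdot\nabla=4\nu(B\partial-A\bar\partial)$ and $\operatorname{curl}v=-8\mathrm i\nu Z$, we obtain
$$\operatorname{curl}(\partial_tW-\nu\Delta W+v\cdot\nabla W+W\cdot\nabla v)=32\mathrm i\nu^2L\theta.\tag{6}$$
Here the coefficients are evaluated on $v$, and
$$L=\mathcal T\partial\bar\partial+(\bar\partial Z)\partial-(\partial Z)\bar\partial,\qquad\mathcal T=\partial\bar\partial+A\bar\partial-B\partial-\frac1{4\nu}\partial_t.$$

### Formal amplitudes

For indeterminates $p,q$, define $\Lambda$ by $1-\Lambda=(pq)^{-2}e^{-pz-q\bar z}Le^{pz+q\bar z}$. Explicitly,
$$\begin{aligned}1-\Lambda={}&\Big[1+\frac{\partial+A}p+\frac{\bar\partial-B}q+\frac{\mathcal T}{pq}\Big]\Big(1+\frac\partial p\Big)\Big(1+\frac{\bar\partial}q\Big)\\&+\frac{(\bar\partial Z)}{pq^2}\Big(1+\frac\partial p\Big)-\frac{(\partial Z)}{p^2q}\Big(1+\frac{\bar\partial}q\Big).\end{aligned}$$
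Thus $\Lambda$ is a polynomial in $p^{-1},q^{-1}$ with no constant term, and we can define the formal series
$$\mathbf a=\sum_{l\ge0}\Lambda^l1=\sum_{j,k\ge0}a_{jk}p^{-j}q^{-k},\qquad a_{jk}\in\mathcal R.$$
Setting $q^{-1}=0$ or $p^{-1}=0$ in $(1-\Lambda)\mathbf a=1$ gives
$$a_{j0}=(-1)^j\sum_{l=0}^j\partial^{j-l}(\partial+A)^l1,\qquad a_{0k}=(-1)^k\sum_{l=0}^k\bar\partial^{k-l}(\bar\partial-B)^l1.\tag{7}$$
We will also need
$$a_{00}=1,\qquad a_{10}=-A,\qquad a_{01}=B,\qquad a_{11}=-2AB.\tag{8}$$
The last identity comes from the coefficient of $p^{-1}q^{-1}$, which reads $a_{11}+(2\partial+A)a_{01}+(2\bar\partial-B)a_{10}=0$.

Let $\mathbf X$ be the derivation of $\mathcal R$ defined by
$$\mathbf X(\partial^\alpha\bar\partial^\beta\partial_t^\gamma\Psi)=(p+\partial)^\alpha(q+\bar\partial)^\beta\partial_t^\gamma\mathbf a.$$
Its values are formal series in $p,q$ whose exponents are bounded above. Write
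$$\mathbf X=\sum_{j,k\in\mathbb Z}p^jq^kX_{jk}.$$
Each $X_{jk}$ is a derivation of $\mathcal R$. If $P$ has order at most $m$, then $X_{jk}P=0$ unless $j,k\le m$.

### Realization by steady forces

Fix an open square $U\Subset\Omega$ with sides parallel to the axes, a closed square $\Sigma\subset U$, and $\chi\in C_c^\infty(U)$ equal to $1$ near $\Sigma$. For $\zeta\in\mathbb C\setminus\{0\}$ and $K\ge1$, take
$$p=\mathrm iK\zeta,\qquad q=\mathrm iK\bar\zeta,\qquad E_\zeta=e^{pz+q\bar z}.$$
Then $|E_\zeta|=1$.

**Lemma 6.** *There are complex-valued steady forces $g_\zeta$, with real and imaginary parts in $F^\infty$, such that $\|g_\zeta\|_{H^s}\le C_sK^{s+4}$ for all $s$ and the following holds. For every $N\ge1$ and every smooth divergence-free $v$ with bounded derivatives, there is a divergence-free field $W_\zeta[v]$, supported in $\operatorname{supp}\chi$, with these properties.*

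*(i) For each $s$ there is $s'=s'(s,N)$ such that, on any time interval,*
$$\|W_\zeta[v]\|_{C^s}\le CK^{s+1},\qquad\|W_\zeta[v]-W_\zeta[v']\|_{C^s}\le CK^{s+1}\|v-v'\|_{C^{s'}}.$$

*(ii) $\sup_t\|\mathcal L_vW_\zeta[v]-g_\zeta\|\le CK^{4-N}$.*

*(iii) If $P$ has order at most $m$, then on $\Sigma\times\mathbb R$*
$$P'[v]W_\zeta[v]=E_\zeta\sum_{j+k>m-N}p^jq^k(X_{jk}P)[v]+O(K^{m-N}).$$

*The constants are independent of $K$, and depend on $v,v'$ only through bounds on finitely many derivatives. If $v$ is steady, so is $W_\zeta[v]$.*

*Proof.* Write $U=I_1\times I_2$ and choose $\beta_i\in C_c^\infty(I_i)$ with integral $1$. For $G\in C_c^\infty(U)$, put $G_1(x_2)=\int G\,dx_1$ and
$$\mathcal CG=\Big(-\beta_1(x_1)\int_{-\infty}^{x_2}\Big(G_1-\beta_2\iint G\Big),\ \int_{-\infty}^{x_1}(G-\beta_1G_1)\Big).$$
This field has compact support in $U$, and $\mathcal C$ is bounded in every $C^s$ norm. Also $\operatorname{curl}\mathcal CG=G$ when $\iint G=0$. A compactly supported curl-free field in $U$ is the gradient of a compactly supported function. Hence $\mathbb PF=\mathbb P\mathcal C\operatorname{curl}F$ for all $F\in C_c^\infty(U)^2$.

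With the coefficients of $\Lambda$ evaluated on $v$, set
$$g_\zeta=32\mathrm i\nu^2(pq)^2\,\mathbb P\mathcal C(\chi E_\zeta),\qquad\theta=E_\zeta\sum_{l=0}^{N-1}\Lambda^l\chi,\qquad W_\zeta[v]=-2\mathrm i\nu\nabla^\perp\theta.$$
The bound on $g_\zeta$ and (i) follow by differentiation. We have $L\theta=(pq)^2E_\zeta(\chi-\Lambda^N\chi)$ and $\Lambda^N\chi=O(K^{-N})$, so (6) gives (ii). Near $\Sigma$, the amplitude of $\theta$ agrees with $\mathbf a[v]$ in all terms of total degree greater than $-N$. This gives (iii). ∎

## 4. A generic rank bound

The next proposition says that, for a generic force, the actuators can break only boundedly many independent pointwise relations among complete trajectories.

**Proposition 7.** *There is a residual set $\mathcal G_1\subset F^\infty$ with the following property. Let $f\in\mathcal G_1$, $u_1,\dots,u_n\in\mathcal K_f$, $c\in\mathbb C^n$, $x\in\Omega$ and $\tau\ge0$. Suppose that, for all $b$ in some index set,*
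$$\sum_{i=1}^nc_iP_{bi}[u_i](x,l_b\tau)=0,\tag{9}$$
*where the $l_b$ are nonnegative integers and the $P_{bi}\in\mathcal R$ have integer coefficients. Then the matrix*
$$\Big(\sum_{i=1}^nc_i(X_{jk}P_{bi})[u_i](x,l_b\tau)\Big)_{b,\,(j,k)}\tag{10}$$
*has rank at most $C_\Omega nR_f^2$.*

*Proof.* Fix $n,T\in\mathbb N$, $M\in\nu\mathbb N$, and squares $\Sigma\subset U$ as above with rational vertices. Let $D$ be the exponent in Lemma 3 for the bound $2M$, and let
$$r=\lceil3(nD+2n+3)\rceil.$$
Fix also $P_{bi}$ and $l_b$ for $1\le b\le r$, and column indices $(j_\kappa,k_\kappa)$ for $1\le\kappa\le r$. There are countably many choices of all these data.

A *witness* for $f$ is a tuple $(u_1,\dots,u_n,c,x,\tau)$ that satisfies (9) and
$$u_i\in\mathcal K_f,\quad|u_i|\le M,\quad|c|\le1,\quad x\in\Sigma,\quad0\le\tau\le T,\quad|\det\mathsf M|\ge1/T,$$
where $\mathsf M$ is the selected $r\times r$ submatrix of (10). The set $\mathcal E$ of forces that have a witness is closed in $F^\infty$ by (F1).

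It suffices to prove that $\mathcal E$ has empty interior. Indeed, we then define $\mathcal G_1$ as the complement of all the sets $\mathcal E$. For $f\in\mathcal G_1$, normalize $c$ and take $M=\nu\lceil R_f\rceil$. All $r\times r$ minors of (10) then vanish, and $r\le C_\Omega nR_f^2$.

Suppose that $f$ is an interior point of $\mathcal E$. Then, for some $s_0$, we have $f+g\in\mathcal E$ for all $g\in F^\infty$ with $\|g\|_{H^{s_0}}$ small enough.

**Step 1: choice of actuators.** Choose $m\ge1$ so that $|j_\kappa|,|k_\kappa|\le m$ and all $P_{bi}$ and $X_{j_\kappa k_\kappa}P_{bi}$ have order at most $m$. The set
$$\mathcal I=\{(j,k):j,k\le m,\ j+k\ge-2m\}$$
is finite. The functions $\zeta^j\bar\zeta^k$ are linearly independent on $\mathbb C\setminus\{0\}$. So there are a finite set $\mathcal Z\subset\mathbb C\setminus\{0\}$ and complex weights $\mu_{\kappa\zeta}$ such that, for $(j,k)\in\mathcal I$,
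$$\sum_{\zeta\in\mathcal Z}\mu_{\kappa\zeta}(\mathrm i\zeta)^j(\mathrm i\bar\zeta)^k=\begin{cases}1,&(j,k)=(j_\kappa,k_\kappa),\\0,&\text{otherwise.}\end{cases}\tag{11}$$

Put $m_1=10(m+2)$. Choose $s\ge\max(s_0,m_1)$ so large that $H^s$ bounds on the force give $C^{m_1}$ bounds in (F1). For small $\rho>0$, define $K$ and $N$ by
$$K^{s+4}=\rho^{-0.05},\qquad N=20(s+4)+4.$$
Then $K^{4-N}=\rho$, and $N$ does not depend on $\rho$.

List the real and imaginary parts of the pairs $(g_\zeta,W_\zeta)$, $\zeta\in\mathcal Z$, as $(g_\alpha,W_\alpha)$, $1\le\alpha\le2|\mathcal Z|$. For $y\in[-1,1]^{2|\mathcal Z|}$, put
$$g^y=\rho\sum_\alpha y_\alpha g_\alpha.$$
Then $\|g^y\|_{H^s}\le C\rho^{0.95}$. Here and below, constants are independent of $\rho$ and $y$.

For small $\rho$, every $f+g^y$ has a witness. Choose one for each $y$; no measurability is needed. Its trajectories $u_i$ are bounded in $C^{m_1}$. All the points $(x,l_b\tau)$ lie in the closure of $Q=\Omega\times(0,1+T\max_b l_b)$.

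**Step 2: subtracting the ripple.** Let $u$ be one of the $u_i$. For $h\in\mathbb Z$, let $v^{(h)}$ solve (1) with the unperturbed force $f$ and $v^{(h)}(h-2)=u(h-2)$. Take $\phi\in C_c^\infty(-1,1)$ with $\sum_h\phi(t-h)=1$, and put
$$v=\sum_h\phi(t-h)v^{(h)}.$$
Since $f$ is fixed and smooth, (F1) bounds every $C^l$ norm of $v$ independently of $\rho$ and $y$. The energy estimate for $u-v^{(h)}$, followed by (3) with $\varepsilon=0.1$, gives
$$\sup_t\|u-v\|\le C\rho^{0.95},\qquad\|u-v\|_{C^m(\overline Q)}\le C\rho^{0.85}.\tag{12}$$

Set
$$w=\rho\sum_\alpha y_\alpha W_\alpha[v],\qquad\tilde u=u-w.$$
Then $\|w\|_{C^s}\le C\rho^{0.95}$. So $\tilde u$ takes values in $V$, is bounded in $C^{m_1}$, and satisfies $|\tilde u|\le2M$. Moreover,
$$\begin{aligned}&\partial_t\tilde u+\nu S\tilde u+\mathcal B(\tilde u,\tilde u)-f\\&\qquad=(g^y-\mathcal L_vw)-\mathcal B(u-v,w)-\mathcal B(w,u-v)+\mathcal B(w,w).\end{aligned}$$
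By Lemma 6(ii), (2) and (12), the right side is $O(\rho^{1.9})$ in $V'$, uniformly in time. Thus $\tilde u\in\mathcal P_\eta$, with the bound $2M$ and $\eta=C\rho^{1.9}$. The set $\mathcal P_\eta$ does not depend on $y$.

Write $v_i$ and $\tilde u_i$ for the fields obtained from $u_i$.

**Step 3: the actuation matrix and its right inverse.** Using the witness for $y$, define
$$\Phi_b(y)=\sum_ic_iP_{bi}[\tilde u_i](x,l_b\tau),\qquad\mathsf L_{b\alpha}(y)=\sum_ic_i\big(P_{bi}'[v_i]W_\alpha[v_i]\big)(x,l_b\tau).$$
Taylor's formula, (9) and (12) give
$$\Phi(y)=-\rho\,\mathsf L(y)y+O(\rho^{1.8}).\tag{13}$$

By Lemma 6(iii) and (11), for $P=P_{bi}$ we have on $\Sigma\times\mathbb R$
$$K^{-j_\kappa-k_\kappa}\sum_\zeta\mu_{\kappa\zeta}E_\zeta^{-1}P'[v_i]W_\zeta[v_i]=(X_{j_\kappa k_\kappa}P)[v_i]+O(K^{-1}).$$
Indeed, the terms not indexed by $\mathcal I$, and the remainder, are $O(K^{-2m-1})$. Together with (12), this gives a complex matrix $\mathsf C$ with $\|\mathsf C\|\le CK^{2m}$ and $\mathsf L(y)\mathsf C=\mathsf M+o(1)$, uniformly in $y$.

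The matrix $\mathsf M$ is bounded and $|\det\mathsf M|\ge1/T$. Hence $\mathsf L(y)$ has a right inverse of norm at most $C\rho^{-0.05}$. So $\mathsf L^*\mathsf L$ has $r$ eigenvalues that are at least $\rho^{0.1}/C$. The same holds for the real symmetric matrix $\operatorname{Re}(\mathsf L^*\mathsf L)$, because $\operatorname{Re}(\mathsf L^*\mathsf L)\ge\frac12\mathsf L^*\mathsf L$ as Hermitian forms. It follows that, for each fixed $C_1$,
$$\operatorname{meas}\big\{y'\in[-1,1]^{2|\mathcal Z|}:|\mathsf L(y)(y-y')|\le C_1\rho^{0.7}\big\}\le C\rho^{0.65r}.\tag{14}$$

**Step 4: counting.** Sort the parameters $y$ according to the classes of $\tilde u_1,\dots,\tilde u_n$ in Lemma 3, and according to the grid cube of side $\eta$ that contains $(c,x,\tau)\in\mathbb R^{2n+3}$. This produces at most $C\rho^{-1.9(nD+2n+3)}$ groups.

Let $y,y'$ be in the same group, and mark the fields belonging to $y'$ with a prime. By (3), $\|\tilde u_i-\tilde u_i'\|_{C^m(\overline Q)}\le C\rho^{1.7}$. Hence
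$$|\Phi(y)-\Phi(y')|\le C\rho^{1.7}.$$
Also $\|v_i-v_i'\|_{L^2(Q)}\le C\rho^{0.95}$. All derivatives of $v_i$ and $v_i'$ are uniformly bounded, so (3) gives $\|v_i-v_i'\|_{C^l(\overline Q)}\le C_l\rho^{0.85}$ for every $l$. By Lemma 6(i),
$$\|\mathsf L(y)-\mathsf L(y')\|\le C\rho^{0.8}.$$

Subtracting (13) at $y$ and at $y'$ now yields $|\mathsf L(y)(y-y')|\le C\rho^{0.7}$. By (14), each group has outer measure at most $C\rho^{0.65r}$. The groups cover the cube, so
$$1\le C\rho^{\,0.65r-1.9(nD+2n+3)}.$$
The exponent is positive by the choice of $r$. Letting $\rho\to0$ gives a contradiction. ∎

## 5. Distinct trajectories respond independently

Adjoin a variable $Y$ to $\mathcal R$. Extend $\partial$ and $\mathbf X$ to derivations of $\mathcal R[Y]$ by
$$\partial Y=AY+1,\qquad\mathbf XY=\sum_{l\ge0}p^{-l-1}(A-\partial)^l(Y\,\mathbf XA).$$
Then $(p+\partial-A)\mathbf XY=Y\,\mathbf XA$. Consequently
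$$\mathbf X\partial=(p+\partial)\mathbf X\quad\text{on }\mathcal R[Y],\tag{15}$$
because the difference of the two sides is a derivation that vanishes on all generators.

Recall that $\mathbf XA=(p+\partial)\mathbf a$ and $\mathbf XB=(q+\bar\partial)\mathbf a$. By (8),
$$\mathbf XY=Y-p^{-1}\partial Y+q^{-1}BY+\cdots,$$
where the omitted terms involve $p^{-j}q^{-k}$ with $j,k\ge0$ and $j+k\ge2$. Reading off coefficients, and using $\bar\partial A=\partial B$, we get
$$X_{0,-1}Y=BY,\qquad X_{-1,0}Y=-\partial Y,\qquad X_{-1,0}B=-2AB-\partial B.\tag{16}$$
On the subring $\mathbb C[A,B,Y]$ we also get
$$X_{1,-1}=B\frac{\partial}{\partial A},\qquad X_{-1,1}=-A\frac{\partial}{\partial B}.\tag{17}$$

Let $\pi:\mathcal R[Y]\to\mathcal R$ be evaluation at $Y=0$. Induction on $j$ gives
$$\partial^{j+1}Y=\big((\partial+A)^{j+1}1\big)Y+\sum_{l=0}^j\partial^{j-l}(\partial+A)^l1.$$
Also $X_{-j,1}A=0$ and $X_{-j,1}B=a_{j0}$. By (5) and (7), therefore,
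$$X_{-j,1}P_e=2\nu(e_1-\mathrm ie_2)(-1)^j\,\pi\partial^{j+1}Y\qquad(j\ge0).\tag{18}$$
This identity ties $Y$ to the response of the sensor.

Fix $x\in\Omega$. For $u\in\mathcal K_f$ and $I\in\mathcal R[Y]$, define the formal power series
$$\langle I\rangle_u=\sum_{b\ge0}\frac{z^b}{b!}(\pi\partial^bI)[u](x,0)\in\mathbb C[[z]].$$
The map $I\mapsto\langle I\rangle_u$ is a ring homomorphism that turns $\partial$ into $d/dz$. Note that $\langle Y\rangle_u=z+O(z^2)$ is nonzero.

**Lemma 8.** *Let $f\in\mathcal G_1$, $u_1,\dots,u_n\in\mathcal K_f$ and $c\in\mathbb C^n$. The vector space*
$$\mathcal U=\Big\{I\in\mathcal R[Y]:\sum_ic_i\langle I\rangle_{u_i}=0\Big\}$$
*is invariant under $\partial$. If $I\in\mathcal U$ has integer coefficients, then $X_{jk}I\in\mathcal U$ for all $j,k$.*

*Proof.* Invariance under $\partial$ follows by differentiating in $z$. Let $I\in\mathcal U$ have integer coefficients, and apply Proposition 7 with $P_{bi}=\pi\partial^bI$ and $l_b=0$. It shows that the coefficients of the monomials $p^jq^k$ in
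$$\Gamma=\sum_ic_i\sum_{b\ge0}\frac{z^b}{b!}(\mathbf X\pi\partial^bI)[u_i](x,0)$$
span a finite-dimensional subspace of $\mathbb C[[z]]$.

For $J=J_0+J_1Y+J_2Y^2+\cdots$ with $J_l\in\mathcal R$, we have $\mathbf X\pi J=\pi\mathbf XJ-J_1\,\pi\mathbf XY$. Apply this to $J=\partial^bI$ and use (15). We obtain
$$\Gamma=e^{pz}\sum_ic_i\langle\mathbf XI\rangle_{u_i}-\sum_ih_i(z)\,(\pi\mathbf XY)[u_i](x,0)$$
for some $h_i\in\mathbb C[[z]]$. The coefficients of the last sum lie in the span of $h_1,\dots,h_n$. Hence the coefficients of the first term also span a finite-dimensional space.

Fix $k$, and put $F_j=\sum_ic_i\langle X_{jk}I\rangle_{u_i}$. These series vanish for all $j$ greater than some $j_0$. For $l\ge j_0$, the coefficient of $p^lq^k$ in the first term is
$$G_l=\sum_{j\le j_0}\frac{z^{l-j}}{(l-j)!}F_j.$$

Suppose that some $F_j$ is nonzero. Let $\mu=\min_j(\operatorname{ord}F_j-j)$, where $\operatorname{ord}$ is the order of vanishing at $z=0$. Since $\operatorname{ord}F_j-j\ge-j$, the minimum exists and is attained at only finitely many $j$. The coefficient of $z^{l+\mu}$ in $G_l$ is $\sum\gamma_j/(l-j)!$, summed over these $j$, where $\gamma_j\ne0$ is the leading coefficient of $F_j$.

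As $l\to\infty$, the term with the largest $j$ dominates this sum. So $\operatorname{ord}G_l=l+\mu$ for all large $l$, and infinitely many $G_l$ are linearly independent. This contradiction shows that every $F_j$ vanishes. ∎

For a sensor $\sigma=(x,e)$, define the *response* of $u\in\mathcal K_f$ to be
$$\xi(u)=\big((X_{jk}P_e)[u](x,0)\big)_{j,k\in\mathbb Z}.$$

**Proposition 9.** *If $f\in\mathcal G_0\cap\mathcal G_1$, then for every sensor the family $(\xi(u))_{u\in\mathcal K_f}$ is linearly independent over $\mathbb C$.*

*Proof.* **Step 1: the pair $(\langle A\rangle_u,\langle B\rangle_u)$ determines $u$.** Suppose that $u_1$ and $u_2$ have the same pair, and take $c=(1,-1)$ in Lemma 8. In this case $\mathcal U$ is a subalgebra, and it contains $A$ and $B$. Hence it contains $X_{1,-k}A=a_{0k}$ for all $k\ge1$. By (7),
$$a_{0k}=(-1)^{k+1}k\,\bar\partial^{k-1}B+\big(\text{a polynomial in }B,\dots,\bar\partial^{k-2}B\big).$$
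By induction, $\mathcal U$ contains every $\bar\partial^kB$. Since it is $\partial$-invariant and $\bar\partial A=\partial B$, it contains all spatial derivatives of $A$ and $B$. So $u_1(0)-u_2(0)$ vanishes to infinite order at $x$. Lemma 5 and (F2) give $u_1=u_2$.

**Step 2: saturation.** Let $u_1,\dots,u_n$ be distinct and suppose that $\sum c_i\xi(u_i)=0$. Let $\mathcal U$ be the corresponding space in Lemma 8. By (18), $Y\in\mathcal U$. By (16), $BY\in\mathcal U$.

Suppose that $B^lY\in\mathcal U$ for some $l\ge1$. By (16),
$$X_{-1,0}(B^lY)+\partial(B^lY)=-2l\,AB^lY.$$
So $AB^lY\in\mathcal U$. By (17), $B^{l+1}Y=X_{1,-1}(AB^lY)\in\mathcal U$. Thus $B^lY\in\mathcal U$ for every $l$. Applying $X_{-1,1}$ repeatedly gives
$$A^jB^kY\in\mathcal U\qquad\text{for all }j,k\ge0.$$

**Step 3: conclusion.** By Step 1, we can choose $\lambda\in\mathbb C$ so that the series $\varphi_i=\langle A+\lambda B\rangle_{u_i}$ are distinct. By Step 2,
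$$\sum_i\varphi_i^{\,l}\,c_i\langle Y\rangle_{u_i}=0\qquad(0\le l<n).$$
The ring $\mathbb C[[z]]$ is an integral domain, and the Vandermonde determinant of the $\varphi_i$ is nonzero. Hence $c_i\langle Y\rangle_{u_i}=0$, and so $c_i=0$, for every $i$. ∎

## 6. Proofs of the theorems

Put $\mathcal G=\mathcal O\cap\mathcal G_0\cap\mathcal G_1$.

### Proof of Theorem 2

**(a)** Let $u\ne v$ in $\mathcal K_f$ have the same $d$ samples, and suppose that $u$ is not steady. Put $u^b=u(\cdot+b\tau)$ and $v^b=v(\cdot+b\tau)$. By (5), the relations
$$P_e[u](x,b\tau)-P_e[v](x,b\tau)=0,\qquad0\le b<d,$$
have the form (9), with the trajectories $(u,u,v,v)$ and the polynomials $(A,B,A,B)$. The rows of (10) are $\xi(u^b)-\xi(v^b)$. By Proposition 7, their span has dimension at most $4C_\Omega R_f^2$.

By Lemma 4, the trajectories $u^0,\dots,u^{d-1}$ are distinct. Also $u^b\ne v^b$ for each $b$. By Proposition 9, each row is therefore the difference of two distinct members of a linearly independent family, and at least $d$ members occur in total. Any spanning subset of the rows must involve all these members. So the span has dimension at least $d/2$. This is impossible if $C_*>8C_\Omega$.

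The last assertion of (a) follows because $\mathcal A_f$ is compact and the delay map is continuous on it.

**(b)** There are finitely many steady states, so admissibility is an open condition. Let $u\ne v$ be steady. By Lemma 5, $u-v$ vanishes to finite order at each point. By the implicit function theorem, its zero set lies in a countable union of smooth curves, and so has measure zero. At every other point, only two directions $e$ are orthogonal to $u-v$.

**(c)** For $\omega=(u(0),v(0))\in\mathcal A_f^2$ with $u\ne v$, put $h(\omega,t)=\sigma(u(t)-v(t))$. By (F2) and (a), this function is analytic in $t$ and not identically zero. By the energy estimate, (F1) and (3), every $\partial_t^lh$ is Hölder continuous in $\omega\in H\times H$ with any exponent $\vartheta<1$, locally uniformly in $t>0$.

If injectivity fails for $\mathbf t=(t_1,\dots,t_d)$, then $\mathbf t$ lies in the projection of one of the countably many sets
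$$\big\{(\omega,\mathbf t):\partial_t^{l_i}h(\omega,t_i)=0\ne\partial_t^{l_i+1}h(\omega,t_i)\text{ for }1\le i\le d\big\},\qquad l_i\ge0.$$
Near each point of such a set, the mean value theorem shows that any two of its points satisfy $|\mathbf t-\mathbf t'|\le C\|\omega-\omega'\|^\vartheta$. Countably many of these neighbourhoods cover the set. So the exceptional $\mathbf t$ form a set of Hausdorff dimension at most $2\dim_B\mathcal A_f/\vartheta$. This is less than $d$ when $\vartheta$ is close to $1$. ∎

### Proof of Theorem 1

We first show that the forces in $\mathcal O$ for which the given sensor $\sigma$ is admissible form an open dense subset of $F^\infty$. Openness follows from (F3).

Locally, the non-admissible forces form a finite union of closed sets, one for each pair of branches of steady states. If density failed, one of these sets would have interior points. Then two distinct branches would satisfy $\sigma(u(f))=\sigma(v(f))$ on a nonempty open subset of $F^\infty$. Choose $f\in\mathcal G$ in this subset. Differentiating with respect to the force gives
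$$\sigma(\mathcal L_u^{-1}g)=\sigma(\mathcal L_v^{-1}g)\qquad\text{for all }g\in F^\infty.$$

Extend this identity complex-linearly and take $g=g_\zeta$, with $x\in\Sigma$. By Lemma 6(ii), $\mathcal L_u^{-1}g_\zeta=W_\zeta[u]+O(K^{4-N})$ in $H^2$, and likewise for $v$. The sensor is continuous on $H^2$, so Lemma 6(iii) gives
$$\sum_{j+k>1-N}(\mathrm iK)^{j+k}\zeta^j\bar\zeta^k\big(\xi_{jk}(u)-\xi_{jk}(v)\big)=O(K^{4-N})\qquad(K\to\infty).$$
This holds for all $N$ and all $\zeta\ne0$. Comparing powers of $K$, and then monomials in $\zeta,\bar\zeta$, we get $\xi(u)=\xi(v)$. This contradicts Proposition 9, and density follows.

Now let $s=\infty$, and take $f\in\mathcal G$ for which $\sigma$ is admissible. These forces form a residual set. If two signals agree on an interval, they agree for all times by (F2), and Theorem 2(a) gives $u=v$. This proves (a) for $s=\infty$.

Let $s$ be finite. For $l\in\mathbb N$, consider the forces in $F^s$ for which some $u,v\in\mathcal K_f$ have the same signal for all times and satisfy $\|u(0)-v(0)\|\ge1/l$. This set is closed by (F1). It misses a dense subset of $F^\infty$, and that subset is also dense in $F^s$. So the set is nowhere dense. Removing these sets for all $l$, and using (F2), proves (a).

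Finally, (a) implies (b) by the standard compactness argument (compare [13]). Suppose that $\sigma(u(t)-v(t))\to0$, but $\|u(t_n)-v(t_n)\|_{L^\infty}\ge\varepsilon>0$ for some $t_n\to\infty$. By (F1), a subsequence of the translated pairs converges to a pair $\bar u,\bar v\in\mathcal K_f$. These have the same signal for all times, yet $\bar u(0)\ne\bar v(0)$. This contradicts (a). ∎
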